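# Subconvexity for $L$-Functions on $\mathrm{GL}_n$, Uniformly over Number Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a subconvex bound for standard $L$-functions on $\mathrm{GL}_n$ over every number field, in the $t$-aspect and in the Archimedean aspect under uniform parameter growth. The saving in the exponent $n/4$ is at least $1/27$ in every rank and tends to $1/16$. The bound is polynomial in the level and the discriminant, with constants independent of the field and of its degree.

## 1. Introduction

Let $\pi$ be a cuspidal representation of $\mathrm{GL}_n$ over a number field of degree $d$. The subconvexity problem in the $t$-aspect asks for some $\delta>0$ such that
$$L(\tfrac12+it,\pi)\ll(1+|t|)^{d(n/4-\delta)+\varepsilon}.$$

Michel and Venkatesh [MV] solved it for $n\le2$ over all number fields. For $n=3$ over $\mathbb Q$, the first results are those of Xiaoqing Li [Li1] for self-dual forms and of Munshi [Mun] in general. Over arbitrary number fields, Qi [Qi] obtained $\delta=1/8$ for spherical self-dual forms on $\mathrm{GL}_3$, using the non-negativity of central values. Schumacher [Sch] recently obtained $\delta=1/36$ without self-duality.

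For general $n$, Nelson [Nel2] proved subconvexity over $\mathbb Q$, with $\delta\asymp n^{-4}$. Yang [Yan], also over $\mathbb Q$, improved this to $\delta=1/(4(n+1)(3n-1))$. Both proofs use amplification, and both savings tend to zero with the rank.

In this paper we treat all ranks and all number fields, with a saving bounded away from zero. No self-duality, sphericity or temperedness is required of $\pi$.

### 1.1. Statement of Results

Let $F$ be a number field of degree $d$ and discriminant $d_F$, and put $D=2|d_F|$. For $v\mid\infty$ let $N_v=[F_v:\mathbb R]$. For $T=(T_v)_{v\mid\infty}$ put $\mathrm N(T)=\prod T_v^{N_v}$.

Let $n\ge2$, and let $\pi$ be a unitary cuspidal representation of $\mathrm{GL}_n$ over $F$, of conductor $\mathfrak q$. The Langlands parameter of $\pi_v$, restricted to $\mathbb C^\times$, is a sum of characters $z^{\mu_{v,j}}\bar z^{\mu'_{v,j}}$. Fix $0<c_0\le1$ and assume that
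$$c_0T_v\le1+|\mu_{v,j}|\le T_v\qquad(v\mid\infty,\ 1\le j\le n).\tag{1.1}$$
No relation among the $T_v$ is imposed. The convexity bound in this aspect is $\mathrm N(T)^{n/4+\varepsilon}$. Put
$$r=\lceil n/2\rceil,\qquad\delta_n=\frac{nr}{2(n+1)(4n+1)}.$$
Thus $\delta_2=1/27$, $\delta_3=3/52$ and $\delta_4=4/85$. We have $\delta_n\ge1/27$ for all $n$, and $\delta_n\to1/16$.

**Theorem 1.1.** *For every $\varepsilon>0$ there is $A=A(n,c_0,\varepsilon)$ such that, for every $F$ and every $\pi$ satisfying* (1.1),
$$|L(\tfrac12,\pi)|\le(D\,\mathrm N\mathfrak q)^A\,\mathrm N(T)^{n/4-\delta_n+\varepsilon}.$$

Applying the theorem to twists of $\pi$ gives the following.

**Corollary 1.2.** (1) *Fix $F$ and any $\pi$. For unitary Hecke characters $\chi$ of bounded finite conductor and analytic conductor $C(\chi)$,*
$$L(\tfrac12,\pi\otimes\chi)\ll C(\chi)^{n/4-\delta_n+\varepsilon}.$$
*In particular, $L(\frac12+it,\pi)\ll(1+|t|)^{d(n/4-\delta_n)+\varepsilon}$.*

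(2) *For $B\ge1$ there is $t_0=t_0(n,B)$ with the following property. If $|d_F|\,\mathrm N\mathfrak q\le B^d$ and all $|\mu_{v,j}|\le B$, then*
$$|L(\tfrac12+it,\pi)|\le|t|^{d(n/4-1/28)}\qquad(|t|\ge t_0).$$

Part (2) saves a power of the conductor at a *fixed* height $t$ as the degree grows, for instance along a class field tower.

Theorem 1.1 is the case $m=1$ of a result on Rankin–Selberg $L$-functions.

**Theorem 1.3.** *Let $m\mid n+1$. Let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}_m$ over $F$, unramified at the finite places. Suppose that its Archimedean components are tempered, with parameters bounded by $1/c_0$. Then, under* (1.1),
$$|L(\tfrac12,\Pi\times\pi)|\le(D\,\mathrm N\mathfrak q)^A\,\mathrm N(T)^{m(n/4-\delta_n)+\varepsilon},\qquad A=A(n,c_0,\varepsilon).$$

### 1.2. Remarks on Low Rank and on Other Aspects

For $\mathrm{GL}_3$ our exponent is $9/13$, which improves the exponent $13/18$ of [Sch]. For $\mathrm{GL}_3\times\mathrm{GL}_2$ it is $25/18$. Both $L$-functions of [Qi] are therefore subconvex without self-duality and without a lower bound on each $T_v$, the second under the temperedness assumption of Theorem 1.3.

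We do not reach the exponents known in special low-rank cases. These include $5/8$ and $5/4$ for self-dual forms [Qi] and, over $\mathbb Q$, the exponents of [LNQ], [ALM] and [Han]. Our bounds are not subconvex in $\mathfrak q$ or $D$ alone, and (1.1) excludes conductor dropping.

### 1.3. Features of the Proof

We bound a $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$ period by the Cauchy–Schwarz inequality, in the tradition of [BR, MV]. As in [Yan], the Eisenstein series is placed on the larger group. Microlocalized vectors come from Nelson and Venkatesh [NV]. Their construction in the Kirillov model and the use of wave packets follow [Nel2]. Exploiting the centralizers in both groups through a volume bound is an idea of Marshall [Mar] and Nelson [Nel1], developed further in [HN].

We depart from these works at three points.

1. There is no amplifier. The vector on $\mathrm{GL}_{n+1}$ is localized at a frequency $S$ smaller than $T$, and is then translated by a large unipotent element. This shortens the implicit family, in the spirit of [JM, BJN].
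2. The volume bound gains in $r\ge n/2$ directions at once. This is why the saving does not decay with $n$.
3. The resulting lattice point count is averaged against $|\varphi|^2$, for $\varphi\in\pi$, by the Rankin–Selberg method. This handles the cusp without loss, and units and ideal classes never enter.

### Notation

Constants in $O$ and $\ll$ depend only on $n,c_0,\varepsilon$, and $\varepsilon$ may change from line to line. We write $X\lesssim Y$ for
$$|X|\le(D\,\mathrm N\mathfrak q)^{O(1)}\mathrm N(T)^\varepsilon\,Y.$$
A positive number is *polynomial* if it and its inverse are at most $(D\,\mathrm N\mathfrak q)^{O(1)}$. Minkowski's bound gives $e^d\le D^{O(1)}$. Hence $\lesssim$ absorbs a factor $O(\log2T_v)$ at every Archimedean place.

# Part 1. Number Theoretic Preliminaries

## 2. Groups and Whittaker Functions

Let $G=\mathrm{GL}_{n+1}$, and let $H=\mathrm{GL}_n$ be its upper left block. Let $U_H$ and $P_H$ be the upper unipotent and mirabolic subgroups of $H$. Write $[G]=G(F)\backslash G(\mathbb A)$, and likewise $[H]$. Put
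$$\mathcal H_y=\{h\in[H]:y\le|\det h|<ey\},\qquad u(x)=\begin{pmatrix}1_n&x\\0&1\end{pmatrix}.$$
The $e_j$ are the standard column vectors, and $\psi$ is the standard character of $\mathbb A/F$.

Haar measures over $\mathbb R$ and $\mathbb C$ are fixed once and for all. At finite places, maximal compact subgroups have mass one. The usual global normalizations differ from these by polynomial factors. For the volume of $F^\times\backslash\mathbb A^1$, this uses the regulator bound of [Fri].

A *box* is a set $\{\xi:|\xi_v|\le C\text{ for all }v\mid\infty\}$ with $C\ll1$. By a packing argument, any translate of a box in $F_\infty$ contains $e^{O(d)}$ elements of the ring of integers $\mathcal O$.

We realize local unitary generic representations in their Whittaker models. The $L^2$-norm of the restriction to the mirabolic subgroup, modulo the upper unipotent subgroup, is invariant [Ber, Bar], and we use it throughout. At Archimedean places these restrictions include all smooth $\psi$-equivariant functions of compact support [Jac, Kem].

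At a finite place $\mathfrak p$, let $\partial$ generate the local different, and put $t_{\mathfrak p}=\operatorname{diag}(\partial^{-n},\dots,\partial^{-1})\in H$. Spherical vectors and newvectors, on either group, are normalized by $W(t_{\mathfrak p})=1$.

**Definition 2.1.** A factorizable $\varphi\in\pi$ is *admissible* if its finite components are the normalized newvectors and, for $v\mid\infty$,
$$\|\varphi_v\|\ll1,\qquad\|\mathcal D\varphi_v\|\ll T_v^{O(1)}$$
for all monomials $\mathcal D$ of degree at most $n^2$ in a fixed basis of $\operatorname{Lie}H(F_v)$.

## 3. A Bound at the Edge of the Critical Strip

Bounds of the following kind are due to Xiannan Li [Li2]; see also [ST]. We include a proof because uniformity in $d$ is needed.

**Lemma 3.1.** *We have $L(1+\varepsilon,\pi\times\tilde\pi)\lesssim1$, and likewise for $\Pi$.*

*Proof.* The Dirichlet series $-L'/L$ has non-negative coefficients [HR]. Its coefficient at $\mathfrak p^j$ is at most $n^2\mathrm N\mathfrak p^j\log\mathrm N\mathfrak p$. The Hadamard factorization gives
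$$-\frac{L'}L(1+\varepsilon)\le\tfrac12\log C+O(d),$$
where the analytic conductor $C$ is at most $(D\,\mathrm N\mathfrak q\,\mathrm N(T))^{O(1)}$ by [BH]. There are $O_Y(d)$ prime power ideals of norm at most $Y$. Therefore
$$\log L(1+\varepsilon,\pi\times\tilde\pi)\le O_Y(d)+\frac{\log C}{2\log Y}.$$
Take $Y$ large in terms of $n$ and $\varepsilon$. ∎

## 4. Lattice Points Weighted by a Cusp Form

Let $h\in H(\mathbb A)$, and fix a box $\mathcal B$. Let $\nu(h)$ be the number of columns $\xi\in F^n$ with $h^{-1}\xi\in\mathcal B\times\hat{\mathcal O}^n$. Let $\nu'(h)$ be the number of rows $\xi\in F^n$ with $\xi h\in\mathcal B\times\hat{\mathcal O}^n$.

Let $\|\cdot\|$ be the usual adelic height. Choose $\xi_1\ne0$ maximizing $\alpha_1=\|h^{-1}\xi_1\|^{-1}$. Pass to $F^n/F\xi_1$ with the quotient norms, and repeat. This produces $\alpha_1,\dots,\alpha_n$, with product $|\det h|$. Minkowski's theorem [BV], applied to the subquotients of rank two, gives
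$$\alpha_{i+1}\le D^{O(1)}\alpha_i.$$
By the product formula and packing, a line of height $1/\alpha$ has $\lesssim1+\alpha$ vectors in any translate of a box. Counting along the flag and along the dual flag, we obtain
$$\nu(h)\lesssim\Theta:=\prod_i(1+\alpha_i),\qquad\nu'(h)\lesssim\prod_i(1+\alpha_i^{-1})=\frac{\Theta}{|\det h|}.\tag{4.1}$$

**Lemma 4.1.** *Let $\varphi$ be admissible and $y>0$. Let $f\ge0$ be supported in a box in $F_\infty^n$, and extend it to $\mathbb A^n$ as $f\otimes1_{\hat{\mathcal O}^n}$. Then*
$$\int_{\mathcal H_y}|\varphi(h)|^2\sum_{\xi\ne0}f(\xi h)\,dh\lesssim y^{-1-\varepsilon}\int_{F_\infty^n}f,\tag{4.2}$$
$$\int_{\mathcal H_y}|\varphi|^2\Big(1+\frac{\alpha_1^n}y+\frac y{\alpha_n^n}\Big)\lesssim1,\tag{4.3}$$
$$\int_{\mathcal H_y}|\varphi|^2\,(\nu-1)\nu'\lesssim1+y.\tag{4.4}$$

*Proof.* Rankin–Selberg unfolding [JS] gives
$$\int_{[H]}|\varphi(h)|^2\sum_{\xi\ne0}f(\xi h)|\det h|^{1+\varepsilon}dh=c\int_{U_H(\mathbb A)\backslash H(\mathbb A)}|W_\varphi(h)|^2f(e_n^{\mathsf T}h)|\det h|^{1+\varepsilon}dh,\tag{4.5}$$
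with $c$ polynomial. The finite places prime to $\mathfrak q$ contribute $\lesssim1$, by Lemma 3.1.

At the other places we fibre over the last row $\eta$. Take $h_\eta$, with last row $\eta$, to be a scalar times an element of the maximal compact subgroup. The fibre integral is
$$I_v(\eta)=\int_{U_H\backslash P_H}|W_v(ph_\eta)|^2\,|\det ph_\eta|_v^\varepsilon\,dp,$$
and $\eta$ is bounded.

For $\mathfrak p\mid\mathfrak q$, invariance under the principal congruence subgroup bounds $|\det p|$ polynomially on the support. The norm of the newvector is polynomial, by its explicit formula [Mat] and the bounds towards Ramanujan in [MS].

For $v\mid\infty$, write $p=\operatorname{diag}(y_1,\dots,y_{n-1},1)k$ with $k$ unitary. A derivative along $\operatorname{Ad}(k^{-1})$ of the $i$-th simple root space multiplies $W_v(p)$ by a constant multiple of $y_i/y_{i+1}$. Hence $\int|W_v(p)|^2|\det p|^2dp$ is bounded by the square of a Sobolev norm of order $n(n-1)/2$. Hölder's inequality gives $I_v(\eta)\ll T_v^{O(\varepsilon)}$.

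Thus (4.5) is $\lesssim\int f$, and (4.2) follows.

Now let $f$ be the indicator function of a box. For $h\in\mathcal H_y$ there is a row $\xi$ with $\|\xi h\|=\alpha_n$. Choose a positive real scalar $z$, with $|z|_{\mathbb A}^n\in e^{\mathbb Z}$, such that $|z|_{\mathbb A}\alpha_n$ is polynomial and small enough for Minkowski's theorem to apply to this line. Then the sum in (4.5) is at least $1$ at $zh$. Since $|\varphi(zh)|=|\varphi(h)|$, we get
$$\int_{\mathcal H_y}|\varphi|^2(y/\alpha_n^n)^{1+\varepsilon}\lesssim1.$$
As $y/\alpha_n^n\gtrsim1$, this bounds the first and third terms of (4.3).

For the second term, apply the same argument to $\varphi(h^{-\mathsf T})$. This form has the same principal level and the same relative Sobolev bounds. The product of its local norms is also the same, because that product is determined by the Petersson norm.

Finally, $\Theta\lesssim\max_{0\le k\le n}\alpha_1\cdots\alpha_k$, and $\nu>1$ forces $\alpha_1\gtrsim1$. In that case $(\alpha_1\cdots\alpha_k)^2\lesssim\alpha_1^n$ for $k\le n/2$. For $k>n/2$,
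$$(\alpha_1\cdots\alpha_k)^2\lesssim y^2\alpha_n^{-2(n-k)}\le y^2(1+\alpha_n^{-n}).$$
So (4.4) follows from (4.1) and (4.3). ∎

## 5. Wave Packets

Put $\kappa=(n+1)/m$. For $t\in\mathbb R^\kappa$ define
$$\Sigma_t=\Pi|\cdot|^{it_1}\boxplus\dots\boxplus\Pi|\cdot|^{it_\kappa},\qquad\Delta(t)=\prod_{i<j}(t_i-t_j),$$
$$\prod_jL(s+it_j,\Pi\times\tilde\pi)=\sum_{\mathfrak n}\lambda_t(\mathfrak n)\,\mathrm N\mathfrak n^{-s}.$$

At $\mathfrak p\nmid\mathfrak q$ we take the spherical vector of $\Sigma_{t,\mathfrak p}$. At $\mathfrak p\mid\mathfrak q$ we multiply its restriction to $H$ by the indicator function of
$$e_n^{\mathsf T}t_{\mathfrak p}^{-1}h\equiv e_n^{\mathsf T}\pmod{\mathfrak q}.$$
The result is an average, with unimodular weights, of the translates of the spherical vector by $u(x)$, for $x\in\mathfrak q^{-1}\mathcal O_{\mathfrak p}^n$. Its norm is therefore no larger, and it is invariant under the principal congruence subgroup $K(\mathfrak q^2)$.

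Given Archimedean vectors $W_t=\otimes_vW_{t,v}$, let $E_t\in\Sigma_t$ be the automorphic form with the resulting Whittaker function. It is an Eisenstein series if $\kappa>1$. We consider
$$\Psi=\int k(t)E_t\,dt.$$
Here $k$ is smooth, supported in a compact subset of $\{\Delta\ne0\}$ modulo the line $\mathbb R(1,\dots,1)$, and of rapid decay along that line. The Sobolev norms of $W_t$ will grow polynomially in $t$. So $\Psi$ is smooth and of uniform moderate growth.

**Lemma 5.1.** (1) *We have*
$$\|\Psi\|_{L^2([G])}^2\lesssim\int|k(t)/\Delta(t)|^2\,(1+|t|)^{O(d)}\,\|W_t\|^2\,dt.$$

(2) *Let $\varphi$ be admissible. Then $\int_{\mathcal H_y}\Psi\bar\varphi$ is a fixed polynomial constant times the integral of $W_\Psi\overline{W_\varphi}$ over the corresponding part of $U_H(\mathbb A)\backslash H(\mathbb A)$. In the finite part of this integral, the set where $\det(t_{\mathfrak p}^{-1}h_{\mathfrak p})$ generates $\mathfrak n$ at every $\mathfrak p$ contributes*
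$$c\,\mathrm N\mathfrak n^{-1/2}\int k(t)\lambda_t(\mathfrak n)\,dt,$$
*where $c$ is polynomial and independent of $\mathfrak n$.*

*Proof.* (1) By the Plancherel formula [MW], $\|\Psi\|^2$ is bounded by the integral of $|k(t)|^2$ against the squared norm of the inducing section. The local Jacquet integral is an isometry from the induced model to the Whittaker model, up to a normalizing constant [FLO, Appendix A]. Combine this with Shahidi's formula for the Whittaker coefficient [Sha] and the Rankin–Selberg formula for norms in $\Pi$. The squared norm of the section is then
$$\lesssim\|W_t\|^2\,\big(\operatorname{Res}_{s=1}L(s,\Pi\times\tilde\Pi)\big)^\kappa\prod_{i<j}|L(1+it_i-it_j,\Pi\times\tilde\Pi)|^2.$$
Now apply the convexity bound to $(s-1)L(s,\Pi\times\tilde\Pi)$.

(2) Expand $\Psi$ in Fourier series along successive columns, starting with the last (compare [IY]). The constant term along the last column vanishes if $m\ge2$. If $m=1$, its restriction to $H$ is an integral of Borel Eisenstein series, so it is orthogonal to $\varphi$ on each level set of $|\det|$. Every other degenerate term is invariant under the unipotent radical of a proper parabolic subgroup of $H$, and contributes nothing because $\varphi$ is cuspidal. The generic term unfolds as stated.

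The finite integrals are evaluated by Shintani's formula, its analogue for newvectors [Mat], and Cauchy's identity. At $\mathfrak p\mid\mathfrak q$, the congruence condition restricts the sum to partitions with at most $n-1$ parts and introduces a polynomial volume factor. The Euler factor is unchanged, because $L(s,\pi_{\mathfrak p})$ has degree at most $n-1$. ∎

# Part 2. Analysis over Archimedean Fields

In this part $K=F_v$ is $\mathbb R$ or $\mathbb C$, $N=[K:\mathbb R]$, and $v$ is dropped from the notation. We write $|\cdot|$ for Euclidean norms, and $\psi(z)=e^{i\ell(z)}$ with $\ell$ real linear. The real Lie algebras $\mathfrak g$ and $\mathfrak h$ are identified with their duals by $\ell(\operatorname{tr}XY)$.

With a large constant $Q_0$, to be fixed in §7, put
$$Q=\max\big(Q_0,\,T^{n/(4n+1)}\big),\qquad S=Q^4.$$
Then $(T/S)^n\le Q$, with equality for large $T$.

Let $\theta\in\mathfrak g$ be the shift defined by $\theta e_j=e_{j+1}$ and $\theta e_{n+1}=0$. Its centralizer is $\mathfrak c=K[\theta]$. For $X\in\mathfrak g$ define
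$$\tau(X)=\ell(\operatorname{tr}\theta X),\qquad\hat X=Q^{-2}\big(X-iS\tau(X)\big).$$
A *word* of length $j$ is a product $\hat X_1\cdots\hat X_j$ with all $|X_i|\le1$. The empty word is allowed.

## 6. The Test Vector on $\mathrm{GL}_{n+1}$

Let $\mathbf d=\operatorname{diag}(S^n,\dots,S)$. Fix a nonzero smooth function $\beta$ on the lower triangular $n\times n$ matrices, supported in the ball of radius $1/2$. Define $W\in C_c^\infty(U_H\backslash H,\psi)$ on the open cell by
$$W(\mathbf db)=\text{const}\cdot\beta\big(Q^2(b-1)\big)\qquad(b\text{ lower triangular}),$$
with the constant chosen so that $\|W\|=1$. On its support, $|\det h|\asymp S^{n(n+1)/2}$.

**Lemma 6.1.** *Let $\Sigma$ be an irreducible unitary generic representation of $G$ whose infinitesimal character is bounded by $B\ge1$. Regard $W$ as a vector in $\Sigma$. For every word $\mathcal D$ of bounded length, $\|\mathcal DW\|\ll B^{O(1)}$, and the support of $\mathcal DW$ in $H$ lies in that of $W$.*

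*Proof.* It suffices to show that $\hat X$ acts on $\beta$ as a differential operator of bounded order whose coefficients, with all their derivatives, are $\ll B^{O(1)}$.

Extend $W$ to a Whittaker function on $G$, and put $f(g)=W(\mathbf dg)$. Let $L(Y)$ denote the left derivative. The right derivative of $f$ along $X$ at $b$ is $L(\operatorname{Ad}(b)X)f(b)$. Moreover $\operatorname{Ad}(b)X=X+Q^{-2}X'$, where $X'$ is a bounded smooth function of $Q^2(b-1)$. We split this matrix into three parts.

For strictly upper triangular $Y$ we have $L(Y)f=iS\tau(Y)f$. So that part, together with the scalar term of $\hat X$, contributes the bounded function $i\tau(X')$.

For lower triangular $Y\in\mathfrak h$, the operator $Q^{-2}L(Y)$ is a bounded vector field in the variable $Q^2(b-1)$.

It remains to treat the last row, for which we use Kostant's argument [Kos]. Give the elementary matrix $E_{ij}$ the weight $i-j+1$. If $K=\mathbb C$, work separately in each factor of the complexified Lie algebra. Consider the enveloping algebra modulo the Whittaker relations, filtered by weight. Its associated graded is the polynomial ring in the $E_{ij}$ with $i\ge j$.

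The central element $\operatorname{tr}E^k$ has weight $k$. Its symbol contains the last-row variable of weight $k$ linearly, with a nonzero constant coefficient. All other last-row variables in it have smaller weight. We now induct on the weight. The last-row element of weight $k$ acts on $W$, from the left, as a combination of monomials $Y_1\cdots Y_j$ of total weight at most $k$ in lower triangular elementary matrices of $\mathfrak h$. The coefficients are $\ll B^{O(1)}$.

Passing from $W$ to $f$ multiplies an element of weight $k$ by $S^{1-k}$. Hence $Q^{-2}$ times the last-row derivative of $f$ is a combination of the terms $\prod_i(Q^{-2}L(Y_i))f$. The additional factor is at most $S^{(1-j)/2}$ if $j\ge1$, and is $S^{1/2-k}$ if $j=0$. Both are at most $1$. ∎

We record an identity that will be used on both groups. Let $\mathfrak l\subset\mathfrak g$ be a subalgebra with orthonormal basis $X_i$. Let $p$ be a real homogeneous polynomial of degree $j$ in the $X_i$, with bounded coefficients, and let $Y\in\mathfrak l$ be its gradient at $\tau|_{\mathfrak l}$. Substituting $X_i=iS(\tau(X_i)-iQ^{-2}\hat X_i)$ into the symmetrization of $p$ gives
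$$(iS)^{1-j}\operatorname{sym}(p)=iS\,p(\tau)+\big(Y-iS\tau(Y)\big)+\mathcal R.\tag{6.1}$$
Here $\mathcal R$ is a bounded combination of words in $\mathfrak l$ of length at most $j$.

Take $\mathfrak l=\mathfrak g$ and $p(\xi)=\ell(\zeta\operatorname{tr}\xi^j)/j$, where $|\zeta|\le1$. Then $Y=\zeta\theta^{j-1}$ and $p(\tau)=\tau(Y)=0$, and $\operatorname{sym}(p)$ is central. Therefore every bounded element of $\mathfrak c$ acts on $\Sigma$ as a combination of words, with coefficients $\ll B^{O(1)}$.

For a small constant $\eta>0$, to be fixed in §8, put
$$J=\{\exp(Q^{-2}X)\exp(Y):X\in\mathfrak c^\perp,\ Y\in\mathfrak c,\ |X|,|Y|\le\eta\}.$$
Then $\operatorname{vol}J\asymp Q^{-2Nn(n+1)}$. Every element of $JJ^{-1}$ has the form
$$c+O(Q^{-2}),\qquad c\in\mathfrak c,\quad c=1+O(\eta).\tag{6.2}$$

**Lemma 6.2.** *There is a set of $O(1)$ operators $\mathcal D$ in the enveloping algebra, each satisfying $\|\mathcal DW\|\ll B^{O(1)}$ in every $\Sigma$ as above, such that for all smooth $\Psi$ on $G$,*
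$$|\Psi(g)|^2\ll\frac1{\operatorname{vol}J}\sum_{\mathcal D}\int_J|\mathcal D\Psi(gj)|^2\,dj.$$

*Proof.* Apply the Euclidean Sobolev inequality to
$$(X,Y)\mapsto e^{-iQ^2\tau(X)}\,\Psi\big(g\exp(Q^{-2}X)\exp Y\big).$$
A derivative in $Y$ applies an element of $\mathfrak c$ to $\Psi$. Since $\tau$ is invariant under $\exp\mathfrak c$, a derivative in the direction $X'$ applies
$$\hat Z+i\tau(X''),\qquad Z=\operatorname{Ad}(e^{-Y})(X'+Q^{-2}X''),$$
where $X''$ is smooth and bounded. So we may take for $\mathcal D$ the products, of bounded length, of the $\hat X$ for $X$ in a basis of $\mathfrak g$ and of the elements of a basis of $\mathfrak c$. ∎

## 7. The Test Vector on $\mathrm{GL}_n$

For $x\in K^n$ put
$$\mathfrak h_x=u(x)^{-1}\mathfrak h\,u(x)=\Big\{X_x=\begin{pmatrix}X&Xx\\0&0\end{pmatrix}:X\in\mathfrak h\Big\}.$$
We let $X_x$ act on $\pi$ as $X$ does.

**Proposition 7.1.** *There exist $x\in K^n$ and a unit vector $\varphi\in\pi$ with the following properties.*

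(1) *The local integral $Z=\int_{U_H\backslash H}W(hu(x))\overline{W_\varphi(h)}\,dh$ satisfies*
$$|Z|^2\gg\big(Q^nS^{-n(n+1)/2}\big)^N.$$

(2) *We have $\|\mathcal D\varphi\|\ll1$ for all words $\mathcal D$ in $\mathfrak h_x$ of length at most $4n^2$.*

(3) *We have $1+|x|\asymp Q$. As $T\to\infty$, uniformly in $\pi$, we have $|x_1|\asymp Q$ and $x_j=o(Q)$ for $j\ge2$.*

*Proof.* For $W'\in C_c^\infty(U_H\backslash H,\psi)$ define $\varphi_x(W')\in\pi$ by
$$\langle\varphi_x(W'),\phi\rangle=\int_{U_H\backslash H}W'(h)\,\psi(e_n^{\mathsf T}hx)\,\overline{W_\phi(h)}\,dh.$$
Fibring over the last row $y$ gives
$$\varphi_x(W')=\int\psi(yx)\,\pi(h_y)^{-1}W'_y\,dy,$$
where $W'_y\in\pi$ is the smooth vector whose restriction to $P_H$ is $W'(ph_y)|\det ph_y|^{-N}$. Thus $\varphi_x(W')$ is smooth, and by Plancherel's theorem
$$\int_{K^n}\|\varphi_x(W')\|^2dx\asymp\int_{U_H\backslash H}|W'(h)|^2|\det h|^{-N}dh.\tag{7.1}$$
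The $H$-invariance of the local integral gives
$$\pi(X)\varphi_x(W')=\varphi_x(X_xW').\tag{7.2}$$

Let $\mathcal D$ run over the words of length at most $4n^2$ in a fixed basis of the mirabolic subalgebra of $\mathfrak g$. Their action on $W$ does not depend on $\Sigma$. By Lemma 6.1 and (7.1), for a large constant $C$ the set
$$\mathcal X=\Big\{x:\varphi_x(W)\ne0,\ \sum_{\mathcal D}\|\varphi_x(\mathcal DW)\|^2\le C\|\varphi_x(W)\|^2\Big\}$$
satisfies
$$\int_{\mathcal X}\|\varphi_x(W)\|^2dx\gg S^{-Nn(n+1)/2}.\tag{7.3}$$
By (7.2), for $x\in\mathcal X$ the normalization $\varphi$ of $\varphi_x(W)$ satisfies (2). The constants so far do not depend on $Q_0$.

We now locate $\mathcal X$. We have $\tau(X_x)=\ell(\operatorname{tr}\xi_xX)$, where $\xi_x$ is the companion matrix with $\xi_xe_j=e_{j+1}$ for $j<n$ and $\xi_xe_n=x$. Write
$$\det(s-\xi)=s^n-\sum_{j=1}^n\chi_j(\xi)s^{n-j},$$
so that $\chi_j(\xi_x)=x_{n+1-j}$.

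For $|\zeta|\ll1$, the invariant polynomial
$$p=\ell(\zeta\chi_j)/(1+|x|)\tag{7.4}$$
has bounded coefficients in an orthonormal basis of $\mathfrak h_x$. To see this, conjugate by a unitary matrix so that $x$ is a multiple of $e_1$. Then only the basis elements in the first column need rescaling, by $(1+|x|^2)^{-1/2}$. Each monomial of $\chi_j$ contains at most one of them.

The central element $\operatorname{sym}(p)$ acts on $\pi$ by a scalar. Apply (6.1) to $\varphi$, and recall that $Y-iS\tau(Y)=Q^2\hat Y$. We obtain
$$x=x^\circ+O\big(Q^{-2}(1+|x|)\big),$$
where $x^\circ$ depends only on $\pi$ and $S$. By the Harish-Chandra isomorphism,
$$x^\circ_{n+1-j}\ll(T/S)^j,\qquad|x_1^\circ|\,S^n=\text{const}\cdot|\mu_1\cdots\mu_n|+O(T^{n-1}).$$
For $Q_0$ large enough, this and (1.1) give (3).

It also follows that $\mathcal X$ lies in a ball of radius $O(1/Q)$. By (7.3), some $x\in\mathcal X$ satisfies (1), with $Z=\|\varphi_x(W)\|$. ∎

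Fix $x$ and $\varphi$ as in the proposition, and write $u=u(x)$.

Suppose that $u^{-1}hu\in JJ^{-1}$ with $h\in H$. Its last row is $e_{n+1}^{\mathsf T}$, so $c=1+O(Q^{-2})$ in (6.2). Hence both $h-1$ and $(h-1)x$ are $O(Q^{-2})$. Therefore
$$\frac{\operatorname{vol}(H\cap uJJ^{-1}u^{-1})}{\operatorname{vol}J}\ll\big(Q^{-2n^2-n}\,Q^{2n(n+1)}\big)^N=Q^{Nn}.\tag{7.5}$$

Call the place *large* if $T\ge T_0$, with $T_0$ to be fixed in §8. The gradient of $\chi_j$ at $\xi_x$ is $q_j(\xi_x)$, where
$$q_j(s)=s^{j-1}-x_ns^{j-2}-\dots-x_{n+2-j}.$$
At a large place, define commuting elements of $\mathfrak h_x$ by
$$Y_k=\big(q_{n+1-k}(\xi_x)/x_1\big)_x,\qquad Y(z)=\sum_{k=1}^rz_kY_k\quad(z\in K^r).$$
At the other places put $Y(z)=0$. In both cases let $h_z=u\exp(Y(z)/Q)u^{-1}\in H$.

**Lemma 7.2.** (1) *As $T\to\infty$, we have $Y_k\to(\theta^{\mathsf T})^k$.*

(2) *There is a set of $O(1)$ operators $\mathcal D$ such that each $\mathcal D\varphi$ satisfies the Archimedean conditions of Definition 2.1 and, for all smooth $\phi$ on $H$,*
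$$|\phi(h)|^2\ll\sum_{\mathcal D}\int_{|z|\le1}|\mathcal D\phi(hh_z^{-1})|^2\,dz.$$

*Proof.* (1) Identify $K^n$ with $K[s]$ modulo the characteristic polynomial of $\xi_x$. Then $e_{b+1}=s^b$ for $b<n$, and $x=s^n$. For $0\le b\le n$, column $b+1$ of $Y_k$ is thus $s^bq_{n+1-k}(s)/x_1$.

If $b<k$, this has degree less than $n$, and its coefficients are $o(1)$ by Proposition 7.1 (3). If $b\ge k$, it is congruent to
$$s^{b-k}(x_1+x_2s+\dots+x_ks^{k-1})/x_1=s^{b-k}+o(1).$$

(2) We may assume that the place is large. Each $Y=\zeta Y_k$ with $|\zeta|=1$ is the gradient of a polynomial (7.4). By (6.1), it acts on $\pi$ as a scalar plus a bounded combination of words of length at most $n$. Since $Y$ is skew-symmetric, pairing with $\varphi$ shows that the scalar has bounded real part. So for some real $\Lambda_Y$, the operator $Y-i\Lambda_Y$ is itself such a combination.

Multiply $z\mapsto\phi(hh_z^{-1})$ by the corresponding unitary character. Then apply the Sobolev inequality with at most one derivative in each real coordinate. The operators that occur are products of at most $2r$ factors $Y-i\Lambda_Y$. Proposition 7.1 (2) gives the required bounds, because $2rn+n^2\le4n^2$. ∎

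## 8. The Volume Bound

Put $x_*=-x_1$ at a large place, and $x_*=1$ otherwise, so that $|x_*|\asymp Q$. Define
$$\mathbf a_0=e_{n+1}^{\mathsf T},\qquad\mathbf b_0=x_*^{-1}u^{-1}e_{n+1},\qquad\Omega=\{(\mathbf a_0j,\,j^{-1}\mathbf b_0):j\in JJ^{-1}\}.$$
The algebra $\mathfrak h_x$ annihilates $\mathbf a_0$ and $\mathbf b_0$. As $T\to\infty$, we have $\mathbf b_0\to e_1$.

**Proposition 8.1.** *For suitable $\eta$ and $T_0$, there is a bounded function $\omega\ge0$ on row vectors, of bounded support, with the following properties.*

(1) *For any row $\mathbf a$ and column $\mathbf b$, the set*
$$\big\{|z|\le1:\big(\mathbf ae^{Y(z)/Q},\,e^{-Y(z)/Q}\mathbf b\big)\in\Omega\big\}$$
*has measure at most $\omega(\mathbf a)$. It is empty unless $\mathbf b$ lies in a ball of radius $O(1/Q)$ determined by $\mathbf a$.*

(2) *The function $\omega^\sharp(\mathbf a)=\sup\{\omega(\mathbf a'):|\mathbf a'-\mathbf a|\le|x_*|^{-1}\}$ satisfies*
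$$\int\omega^\sharp\ll Q^{-Nr}\log Q.$$

*Proof.* If the place is not large, then $Q\ll1$, and a multiple of the indicator function of a ball will do. So assume that it is large.

Every row is uniquely of the form $\mathbf a=\mathbf a_0c(\mathbf a)$ with $c(\mathbf a)\in\mathfrak c$. By (6.2), a point $(\mathbf a,\mathbf b)$ of $\Omega$ satisfies
$$c(\mathbf a)=1+O(\eta+Q^{-2}),\qquad\mathbf b=c(\mathbf a)^{-1}\mathbf b_0+O(Q^{-2}).\tag{8.1}$$
Consequently it also satisfies
$$\mathbf a\theta^i\mathbf b=\mathbf a_0\theta^i\mathbf b_0+O(Q^{-2}).\tag{8.2}$$
The flow moves bounded vectors by $O(1/Q)$, so (8.1) gives the second assertion of (1).

For $c\in\mathfrak c$ near $1$ and $Y\in\mathfrak h_x$, define
$$\Phi(c,Y)=\big(\mathbf a_0\,c\,e^Y\theta^ie^{-Y}c^{-1}\mathbf b_0-\mathbf a_0\theta^i\mathbf b_0\big)_{1\le i\le n}.$$
Since $\Phi(c,0)=0$, we have
$$\Phi(c,Y)-\Phi(c',Y)\ll|Y|\,|c-c'|.\tag{8.3}$$

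Suppose that $z_0$ and $z$ both lie in the set in (1). Apply (8.1) at $z_0$ and (8.2) at $z$. This gives
$$\Phi\big(c(\mathbf ae^{Y(z_0)/Q}),\,Y(z-z_0)/Q\big)\ll Q^{-2}.$$
By (8.3), we may replace the first argument by $c(\mathbf a)$. So (1) holds if, for a suitable constant $C$ independent of $\eta$, we put
$$\omega(\mathbf a)=\operatorname{vol}\{|z|\le2:|\Phi(c(\mathbf a),Y(z)/Q)|\le CQ^{-2}\}$$
when $|c(\mathbf a)-1|\le C(\eta+1/Q)$, and $\omega(\mathbf a)=0$ otherwise. By (8.3) again, $\omega^\sharp$ is bounded by a function of the same form with a larger $C$.

To integrate such a function, we fix $z$ and vary $c$. The mixed derivative of $\Phi_i$ at $(1,0)$, in the directions $\theta^j$ and $Y$, is
$$\mathbf a_0[\theta^j,[Y,\theta^i]]\mathbf b_0=\mathbf a_0(\theta^jY\theta^i+\theta^iY\theta^j)\mathbf b_0.$$
By Lemma 7.2 (1), for $Y=Y(z)$ this tends, as $T\to\infty$, to the Hankel matrix
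$$M(z)=(2z_{i+j-n})_{1\le i,j\le n},$$
where $z_k=0$ unless $1\le k\le r$.

Let $z\ne0$, and let $k$ be the least index with $z_k\ne0$. The submatrix with $k\le i,j\le n$ is triangular with respect to its antidiagonal, whose entries are $2z_k$. Thus
$$\operatorname{rank}M(z)\ge n-r+1\ge r.$$
By compactness of the unit sphere, some $r\times r$ submatrix of $M(z)$ has least singular value $\gg|z|$.

On the ball of $c$ in question,
$$\partial_c\Phi\big(c,Y(z)/Q\big)=Q^{-1}\Big(M(z)+O\big((\eta+o(1))|z|\big)\Big).$$
Choose $\eta$ small and then $T_0$ large. On each slice of the ball in the chosen $r$ coordinates, the chosen $r$ components of $\Phi$ then expand distances by a factor $\gg|z|/Q$. The set of $c$ with $\Phi\ll Q^{-2}$ therefore has measure
$$\ll\min\big(1,(Q|z|)^{-Nr}\big).$$
Integrating over $z\in K^r$ with $|z|\le2$ proves (2). ∎

# Part 3. Proof of Theorem 1.3

## 9. Setup

Condition (1.1) is unchanged when $\pi$ is replaced by $\tilde\pi$. So it suffices to bound $L(s)=L(s,\Pi\times\tilde\pi)$ at $s=\frac12$. This function is entire, since $m\ne n$. Put
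$$X_0=\mathrm N(T)^{n(n+1)/2},\qquad R=\mathrm N(S)^{n(n+1)/2}.$$
Up to polynomial factors, $X_0$ is the square root of the conductor of $L(s)^\kappa$. We have
$$R\lesssim X_0\,\mathrm N(Q)^{-(n+1)/2}\le X_0\,\mathrm N(Q)^{-r}.\tag{9.1}$$

Fix $\phi_0\in C_c^\infty(-1,1)$ with integral $1$. For $0\le\sigma\le1$ let
$$V_\sigma(y)=e^{-\sigma y}\,\big(1_{[0,1]}*\phi_0^{*d}\big)(y)=\int\hat V_\sigma(\rho)e^{-i\rho y}\,d\rho.$$
This function is supported in $[-d,d+1]$, and the integer translates of $V_0$ sum to $1$. For each fixed $B$,
$$\int|\hat V_\sigma(\rho)|(1+|\rho|)^{Bd}\,d\rho\le e^{O_B(d)}.\tag{9.2}$$
Define
$$\mathcal S_\sigma(t,X)=\sum_{\mathfrak n}\frac{\lambda_t(\mathfrak n)}{\mathrm N\mathfrak n^{1/2}}\,V_\sigma\Big(\log\frac{\mathrm N\mathfrak n}X\Big).$$

**Proposition 9.1.** *There is $B\ll1$ such that, for all $X>0$ and $0\le\sigma\le1$,*
$$\int_{\mathbb R^\kappa}|\mathcal S_\sigma(t,X)\Delta(t)|^2(1+|t|)^{-Bd}\,dt\lesssim(1+X)^\varepsilon\big(R+X\,\mathrm N(Q)^{-r}\big).$$

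*Deduction of Theorem 1.3.* Let $\gamma_t(s)$ be the gamma factor of $\prod_jL(s+it_j)$, including the power of the conductor. It is holomorphic for $\operatorname{Re}s\ge\frac12$, because $\pi_v$ is unitary generic and $\Pi_v$ is tempered. The approximate functional equation [IK, Theorem 5.3] gives
$$\prod_j|L(\tfrac12+it_j)|\ll\bigg|\int_{(1)}\prod_jL(\tfrac12+s+it_j)\,\frac{\gamma_t(\frac12+s)}{\gamma_t(\frac12)}\,e^{d\cdot s^2}\frac{ds}s\bigg|.$$
Let $\operatorname{Re}s=\sigma\in\{\varepsilon,1\}$. Stirling's formula, applied to each of the $O(d)$ gamma functions, bounds the quotient by
$$\lesssim X_0^\sigma(1+|t|)^{O(d)}e^{O(d|s|)}.$$

Insert the partition of unity given by $V_0$, with $X=e^j$ for integers $j\ge-d-1$. Use the line $\sigma=\varepsilon$ when $X\le X_0$, and the line $\sigma=1$ otherwise. With $\mathbf 1=(1,\dots,1)$, we get
$$\prod_j|L(\tfrac12+it_j)|\lesssim(1+|t|)^{O(d)}\sum_X\Big(\frac{X_0}X\Big)^\sigma\int e^{-d\rho^2/2}\,|\mathcal S_\sigma(t+\rho\mathbf 1,X)|\,d\rho.$$
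Put $g(y)=e^{-dy^2}L(\frac12+iy)$. Since $\Delta(t+\rho\mathbf 1)=\Delta(t)$, Minkowski's inequality, Proposition 9.1 and (9.1) give
$$\int_{\mathbb R^\kappa}\prod_j|g(t_j)|^2\,|\Delta(t)|^2\,dt\lesssim X_0\,\mathrm N(Q)^{-r}.\tag{9.3}$$

By convexity, $|g|\le M_1$ on $|\operatorname{Im}y|\le1$, where $M_1=(D\,\mathrm N\mathfrak q\,\mathrm N(T))^{O(1)}\ge e$. Let $M_0=\sup_{\mathbb R}|g|$. We may assume that $M_0\ge1$.

The three lines theorem gives $|g|\le eM_0$ for $|\operatorname{Im}y|\le1/\log M_1$. Hence $g'\ll M_0\log M_1$ on $\mathbb R$, and $|g|\ge M_0/2$ on an interval of length $\gg1/\log M_1$. Restricting (9.3) to this interval in each variable, we find
$$|L(\tfrac12)|^{2\kappa}\le M_0^{2\kappa}\lesssim\mathrm N(T)^{\frac{n(n+1)}2-\frac{nr}{4n+1}}.$$
Since $\kappa=(n+1)/m$, this is Theorem 1.3. ∎

## 10. Reduction to a Counting Problem

By Cauchy's identity, the Cauchy–Schwarz inequality and Lemma 3.1,
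$$\sum_{\mathfrak n}|\lambda_t(\mathfrak n)|\,\mathrm N\mathfrak n^{-1-\varepsilon}\lesssim1.$$
The primes dividing $\mathfrak q$ contribute only a polynomial factor here. This proves Proposition 9.1 for $X\le R$. From now on $X>R$.

Let $k_1\in C_c^\infty(\{\Delta\ne0\})$, and put
$$k(t)=\int k_1(t-\rho\mathbf 1)\,\hat V_\sigma(\rho)X^{i\rho}\,d\rho.$$
Form the wave packet $\Psi$ of §5, taking for $W_{t,v}$ the function $W$ of §6, independently of $t$. Let $\varphi$ be the admissible form whose Archimedean components are given by Proposition 7.1. Put
$$u=(u(x_v))_{v\mid\infty},\qquad J=\prod_{v\mid\infty}J_v\times K(\mathfrak q^2).$$

We have
$$\int k(t)\lambda_t(\mathfrak n)\,dt=V_\sigma\Big(\log\frac{\mathrm N\mathfrak n}X\Big)\int k_1(t)\lambda_t(\mathfrak n)\,dt.$$
Hence Lemma 5.1 (2) gives
$$I:=\int_{\mathcal H}\Psi(hu)\overline{\varphi(h)}\,dh=c\prod_vZ_v\cdot\int k_1(t)\,\mathcal S_\sigma(t,X)\,dt.\tag{10.1}$$
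Here $c$ is polynomial, and $\mathcal H$ is a union of $O(d)$ sets $\mathcal H_y$ for which $yX/R$ is polynomial. By Proposition 7.1 (1),
$$\prod_v|Z_v|^2\gtrsim\mathrm N(Q)^n/R.\tag{10.2}$$

Define the multiplicity
$$\mathcal M(h)=\#\{\gamma\in H(F)\backslash G(F):\gamma hu\in H(\mathbb A)\,uJJ^{-1}\}\ge1.$$
By the Cauchy–Schwarz inequality,
$$|I|^2\le\int_{[H]}\frac{|\Psi(hu)|^2}{\mathcal M(h)}\,dh\cdot\int_{\mathcal H}|\varphi(h)|^2\mathcal M(h)\,dh.\tag{10.3}$$

**Lemma 10.1.** *For some $B\ll1$, the first factor in* (10.3) *is*
$$\lesssim\mathrm N(Q)^n\int|k_1(t)/\Delta(t)|^2(1+|t|)^{Bd}\,dt.$$

*Proof.* Apply Lemma 6.2 at every Archimedean place. The first factor is then bounded by a sum of $e^{O(d)}$ terms
$$\frac{e^{O(d)}}{\operatorname{vol}J}\int_{[G]}|\mathcal D\Psi(g)|^2\sum_{\gamma\in H(F)\backslash G(F)}\int_{H(\mathbb A)}\frac{1_J(u^{-1}h^{-1}\gamma g)}{\mathcal M(h)}\,dh\,dg.$$

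Fix $g$, and let $\Gamma_g$ be the set of cosets $\gamma$ with $\gamma g\in H(\mathbb A)uJ$. Suppose that $\gamma g\in huJ$. For every $\gamma'\in\Gamma_g$ we then have $\gamma'\gamma^{-1}hu\in H(\mathbb A)uJJ^{-1}$. Thus $\mathcal M(h)\ge\#\Gamma_g$ on the support of the inner integral.

For each $\gamma$, that support lies in a translate of $H(\mathbb A)\cap uJJ^{-1}u^{-1}$. By (7.5), the whole sum over $\gamma$ is therefore $\lesssim\mathrm N(Q)^n\operatorname{vol}J$.

The infinitesimal character of $\Sigma_{t,v}$ is $O(1+|t|)$. So Lemmas 5.1 (1) and 6.2 give
$$\|\mathcal D\Psi\|^2\lesssim\int|k(t)/\Delta(t)|^2(1+|t|)^{Bd}\,dt.$$
By Minkowski's inequality and (9.2), we may replace $k$ by $k_1$. ∎

**Lemma 10.2.** *The second factor in* (10.3) *is*
$$\lesssim X^\varepsilon\Big(1+\frac XR\,\mathrm N(Q)^{-r}\Big).$$

Assuming this lemma, (10.1)–(10.3) give
$$\Big|\int k_1(t)\,\mathcal S_\sigma(t,X)\,dt\Big|^2\lesssim X^\varepsilon\big(R+X\,\mathrm N(Q)^{-r}\big)\int|k_1(t)/\Delta(t)|^2(1+|t|)^{Bd}\,dt.$$
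Proposition 9.1 follows by duality.

## 11. Completion: Proof of Lemma 10.2

Apply Lemma 7.2 (2) at every Archimedean place, and substitute $h\mapsto hh_z$. This changes $|\det h|$ by a factor $e^{O(d)}$. It then suffices to bound
$$\int_{\mathcal H_y}|\varphi'(h)|^2\,\overline{\mathcal M}(h)\,dh,\qquad\overline{\mathcal M}(h)=\int_{|z_v|\le1}\mathcal M(hh_z)\,dz,$$
where $\varphi'$ is admissible and $yX/R$ is polynomial.

A coset $\gamma\in H(F)\backslash G(F)$ is determined by the row and the column
$$a=(a',a'')=e_{n+1}^{\mathsf T}\gamma,\qquad b=\binom{b'}{b''}=\gamma^{-1}e_{n+1},$$
where $a',b'\in F^n$ and $a'',b''\in F$.

Suppose that $\gamma$ is counted by $\mathcal M(hh_z)$. At the finite places, $a'h$, $h^{-1}b'$, $a''$ and $b''$ are then integral. At each Archimedean place, put
$$\mathbf a=ahu=(a'h,\ a'hx+a''),\qquad\mathbf b=x_*^{-1}(hu)^{-1}b=x_*^{-1}\binom{h^{-1}b'-b''x}{b''}.$$
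Then $(\mathbf ae^{Y(z)/Q},e^{-Y(z)/Q}\mathbf b)\in\Omega$.

By Proposition 8.1 (1), the pair $(a,b)$ contributes at most $\omega(\mathbf a)=\prod_v\omega_v(\mathbf a_v)$ to $\overline{\mathcal M}(h)$. Moreover, once $a$ is given, $x_*\mathbf b$ is confined to a translate of a box. This leaves $e^{O(d)}$ choices for $b''$, and at most $\nu(h)$ choices of $b'$ for each of them. Hence
$$\overline{\mathcal M}(h)\lesssim\nu(h)\sum_{a'\in F^n}f(a'h),\qquad f(\xi)=\sum_{a''\in\mathcal O}\omega(\xi,\ \xi x+a'').$$
The function $f$ is $\lesssim1$ and is supported in a box. Therefore
$$\overline{\mathcal M}(h)\lesssim1+\sum_{a'\ne0}f(a'h)+(\nu(h)-1)\,\nu'(h).\tag{11.1}$$

It remains to estimate $\int f$. Let $s\in F_\infty$ with all $|s_v|\le1$. At each large place, translate $\xi$ by $s_vx_1^{-1}e_1^{\mathsf T}$. This moves $\xi$ by at most $|x_*|^{-1}$ and adds $s_v$ to $\xi x$. At the other places $x_*=1$, so we may add $s_v$ to the last coordinate directly. In either case the definition of $\omega^\sharp$ gives
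$$\int f\le\int\sum_{a''\in\mathcal O}\omega^\sharp(\xi,\ \xi x+a''+s)\,d\xi.$$
Now average over $s$. The translates of the unit box by $\mathcal O$ cover each point at most $e^{O(d)}$ times. So Proposition 8.1 (2) gives
$$\int f\lesssim\int_{F_\infty^{n+1}}\omega^\sharp\lesssim\mathrm N(Q)^{-r}.$$

Finally, apply (4.3), (4.2) and (4.4) to the three terms of (11.1). We obtain
$$\int_{\mathcal H_y}|\varphi'|^2\,\overline{\mathcal M}\lesssim1+y+y^{-1-\varepsilon}\,\mathrm N(Q)^{-r}.$$
Since $yX/R$ is polynomial and $X>R$, Lemma 10.2 follows. This completes the proof of Proposition 9.1, and with it the proofs of Theorems 1.3 and 1.1. ∎
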